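# Cycle covers shorter than 5m/3, and Fan's conjecture on 4-flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every bridgeless graph with $m$ edges has a cycle cover of length at most $(\frac53-\frac1{49152})m$, and the same holds with nonnegative edge weights. This improves the general bound $5m/3$ of Bermond, Jackson and Jaeger (1983) and Alon and Tarsi (1985). One step of the proof also settles Fan's 2017 conjecture on 4-flows, which was known for circuits of length at most 35.

## 1. Introduction

Graphs are finite and may have loops and parallel edges. A *circuit* is a connected 2-regular subgraph. A *cycle* is an edge set in which every vertex has even degree. A *cycle cover* is a family of cycles whose union is the edge set, and its *length* is the sum of their sizes.

### Previous results

The Shortest Cycle Cover Conjecture asserts that every bridgeless graph with $m$ edges has a cycle cover of length at most $7m/5$. The best general bound has been $5m/3$, due to Bermond, Jackson and Jaeger [2] and to Alon and Tarsi [1].

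Better bounds are known under degree restrictions:

- Kaiser, Král', Lidický, Nejedlý and Šámal [9] and Fan [5] improved the bound for minimum degree three.
- Lukoťka [11] proved $212m/135$ for cubic graphs.
- Kompišová and Lukoťka [10] proved approximately $1.6148m+0.0741n_2$, where $n_2$ is the number of vertices of degree two.

None of these improves the general constant, where subdivisions allow arbitrary edge weights. The recently proved 8-cycle double cover theorem (see [12]) gives only $7m/4$ when its longest cycle is discarded.

In his work on short covers, Fan [5] conjectured Theorem 2 below and proved it for $|E(C)|\le19$. Wang, Lu and Zhang extended this to length 27, and Song, Li and Wang to length 35; see [14].

### New results

**Theorem 1.** Let $G$ be a bridgeless graph with weights $w:E(G)\to\mathbb R_{\ge0}$. There are three cycles $Z_1,Z_2,Z_3$ covering $E(G)$ with
$$w(Z_1)+w(Z_2)+w(Z_3)\le\Big(\frac53-\frac1{49152}\Big)\,w(E(G)).$$

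**Theorem 2 (Fan's conjecture).** Let $C$ be a circuit of a graph $G$ such that $G/C$ has a nowhere-zero 4-flow. Then $G$ has a 4-flow that is nonzero on every edge outside $C$ and on more than $\frac34|E(C)|$ edges of $C$.

The saving in Theorem 1 is small and has not been optimized. The $7/5$ conjecture remains open. Theorem 1 is deduced from the following statement.

**Theorem 3.** Let $G$ be 3-edge-connected, let $F$ be a 2-factor meeting every 3-edge cut, and let $w:F\to\mathbb R_{\ge0}$. Then $G$ has a $\mathbb Z_2^2$-flow that is nonzero outside $F$ and whose zero edges have total weight at most $(\frac14-2^{-16})\,w(F)$.

### Method

We adapt the strategy that Haddadan and Newman [7] used to improve Christofides' algorithm on cyclic points of the subtour relaxation. They glue solutions over tight cuts, using a base case in which the pattern at one vertex can be prescribed. In the base case, they use the slack in the remaining cuts to choose connectors whose parity correction can be made cheaper.

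Here we glue flows over tight 4-edge cuts. In the base case we choose two spanning trees, and then bias a random cycle using the same parity polytope (Sections 3 and 5). This handles circuits of $F$ whose weight is spread over many edges.

Circuits with a heavy edge need a different argument (Section 4), which also proves Theorem 2. It uses Kempe switches, which were applied to short circuits in [5, 11].

## 2. Preliminaries

A *cut* is an edge set $\delta(X)$, consisting of the edges with exactly one end in $X$. Over $\mathbb F_2$, the cuts form the orthogonal complement of the cycles. We write $c(G)$ for the number of components of $G$.

We use these standard results.

**(T1)** (Edmonds–Johnson [4].) A vector $z\in[0,1]^E$ is a convex combination of incidence vectors of cycles if and only if
$$\sum_{e\in B}(1-z_e)+\sum_{e\in\delta(X)\setminus B}z_e\ge1$$
for every cut $\delta(X)$ and every $B\subseteq\delta(X)$ of odd size.

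**(T2)** (Tutte, Nash-Williams; see [13].) A graph has two edge-disjoint spanning trees if every partition of its vertices into $p$ parts has at least $2(p-1)$ crossing edges.

**(T3)** (Matroid union; see [13].) Given two matroids with rank functions $r_1,r_2$, the unions of an independent set of each are the independent sets of a matroid. In it, a set $A$ has rank $\min_{B\subseteq A}\big(|A\setminus B|+r_1(B)+r_2(B)\big)$.

**(T4)** (Tutte [15].) A graph has a nowhere-zero 4-flow if and only if it has a nowhere-zero $\mathbb Z_2^2$-flow.

**(T5)** (Edmonds [3].) In a bridgeless cubic graph, the all-$\frac13$ vector is a convex combination of perfect matchings.

**(T6)** (Fleischner [6]; see also [12, §2].) In a loopless 3-edge-connected graph, every vertex $v$ of degree at least four has two edges $vx,vy$ whose replacement by one edge $xy$ leaves a bridgeless graph.

Write $\mathbb A=\mathbb Z_2^2=\{0,\alpha,\beta,\gamma\}$. A *flow* is a map $\varphi:E(G)\to\mathbb A$ whose values sum to zero at each vertex, with loops counted twice.

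In Sections 3–5, $F$ is the edge set of a family of vertex-disjoint circuits of $G$, with weights $w:F\to\mathbb R_{\ge0}$. We identify a circuit with its edge set. Edges outside $F$ are *links*. A flow is *good* if it is nonzero on every link. Every flow of $G/F$ extends to $G$, by choosing one value on each circuit and propagating around it.

The *gain* of a flow is
$$g(\varphi)=\sum_{C}\Big(\frac{w(C)}4-\min_{t\in\mathbb A}w\big(C\cap\varphi^{-1}(t)\big)\Big),$$
where the sum runs over the circuits of $F$. Adding a constant along a circuit of $F$ preserves goodness. Therefore:

> **(∗)** If $\varphi$ is good, some good flow has zero edges of total weight $w(F)/4-g(\varphi)$.

## 3. Turning imbalance into gain

Let $\varphi$ be good and let $\tau\in\mathbb A\setminus\{0\}$. Let $G'$ be a subgraph of $G$ that contains $F$ and contains no link of value $\tau$. For every cycle $Z$ of $G'$, the flow $\varphi+\tau\mathbf 1_Z$ is good.

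Two edges of $F$ are *in series* in $G'$ if every cycle of $G'$ contains both or neither. For distinct edges, this means that they form a cut of $G'$. The resulting *series classes* partition $F$, and each lies in one circuit of $F$.

A *cell* is a nonempty intersection of a series class with $\varphi^{-1}(\{t,t+\tau\})$, for one of the two cosets $\{t,t+\tau\}$. The *imbalance* of such a cell $L$ is
$$i(L)=\big|\,w(L\cap\varphi^{-1}(t))-w(L\cap\varphi^{-1}(t+\tau))\,\big|.$$

**Lemma 4.** Let $I$ be the total imbalance of the cells. There is a good flow $\psi$, equal to $\varphi$ outside $G'$, with $g(\psi)\ge I/8$.

*Proof.* Delete the bridges of $G'$; this changes neither $F$ nor the cycles. Choose any $p_K\in\{\frac14,\frac34\}$ for each series class $K$. Put $z_e=p_K$ for $e\in K$, and $z_e=\frac12$ on the links of $G'$.

We check (T1). Each edge of $F$ contributes at least $\frac14$ to its left side, and each link contributes $\frac12$. Every cut contains an even number of edges of $F$, and no cut has size one. So only cuts consisting of exactly two edges of $F$ need attention. These two edges lie in one class $K$ and contribute $p_K+(1-p_K)=1$. Hence there is a random cycle $Z$ of $G'$ with $\Pr[K\subseteq Z]=p_K$ for all $K$.

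Fix a coset $Q=\{t,t+\tau\}$. Let $F_Q=F\cap\varphi^{-1}(Q)$, and let $I_Q$ be the total imbalance of the cells in $F_Q$. Set $p_K=\frac34$ if the value $t$ has more weight in $K$ than $t+\tau$, and $p_K=\frac14$ otherwise.

Let $\psi=\varphi+\tau\mathbf 1_Z$. In each cell $L\subseteq F_Q$, the edges with $\psi=t$ have expected weight $w(L)/2-i(L)/4$. Thus
$$\mathbb E\,g(\psi)\ge\frac{w(F)}4-\frac{w(F_Q)}2+\frac{I_Q}4 .$$
The right sides for the two cosets sum to $I/4$, so one of them is at least $I/8$. ∎

## 4. Circuits with a heavy edge

For a good flow $\varphi$ and $\tau\ne0$, let $G_\tau(\varphi)$ be $G$ with all links of value $\tau$ deleted. Its series classes have two properties.

**(S1)** *Each series class is a single cell.*

Indeed, suppose $\{e,f\}$ is a cut of $G_\tau(\varphi)$. The corresponding cut of $G$ has flow sum zero, so $\varphi(e)+\varphi(f)\in\{0,\tau\}$.

**(S2)** *Series classes do not cross.* Precisely, list the edges of a circuit $C$ of $F$ in order as $e_1,\dots,e_n$. If $i<j<k<l$, with $e_i,e_k$ in series and $e_j,e_l$ in series, then all four are in series.

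To see this, write $\delta(X)=\{e_i,e_k\}$ and $\delta(Y)=\{e_j,e_l\}$ in $G_\tau(\varphi)$. Choose $X$ to contain the vertices of $C$ between $e_i$ and $e_k$, and $Y$ those between $e_j$ and $e_l$. Since $\delta(X\cap Y)\subseteq\delta(X)\cup\delta(Y)$, we get $\delta(X\cap Y)=\{e_i,e_j\}$.

The next lemma shows that a random switch with one value creates imbalance for another value.

**Lemma 5.** Let $\varphi$ be good, let $Z$ be a uniformly random cycle of $G_\gamma(\varphi)$, and put $\psi=\varphi+\gamma\mathbf 1_Z$. For a circuit $C$ of $F$, let $I_C$ be the total imbalance, with respect to $\psi$, of the series classes of $G_\alpha(\psi)$ contained in $C$. Then
$$\max_{e\in C}w(e)\le\sum_{e\in C}\min\{2w(e),\ \mathbb E\,I_C\}.$$

*Proof.* Call the series classes of $G_\gamma(\varphi)$ the *$\gamma$-classes*; they are fixed. Call those of $G_\alpha(\psi)$ the *$\alpha$-classes*; they are random.

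List $C$ as $e_1,\dots,e_n$ and write $w_i=w(e_i)$. Let $u,s:\mathbb A\to\{\pm1\}$ be the characters with kernels $\{0,\gamma\}$ and $\{0,\alpha\}$, respectively. Put
$$u_i=u(\psi(e_i))=u(\varphi(e_i)),\qquad s_i=s(\psi(e_i))=s(\varphi(e_i))\,(-1)^{\mathbf 1_Z(e_i)} .$$
By (S1), $u_i$ is constant on each $\gamma$-class and $s_i$ is constant on each $\alpha$-class. An $\alpha$-class $L$ has imbalance $|\sum_{e_i\in L}u_iw_i|$.

Define a walk on the real line by $h_0=0$ and $h_i=h_{i-1}+u_iw_i$. It does not depend on $Z$. Let
$$J_{a,b}(y)=\mathbf 1[y<b]-\mathbf 1[y<a]$$
be the signed indicator of a step from $a$ to $b$. These functions satisfy $J_{a,b}+J_{b,d}=J_{a,d}$. We estimate the $L^1$ norm of
$$\Phi=\sum_{i=1}^n s_i\,J_{h_{i-1},h_i}.$$

*Lower bound.* Fix a point $y\notin\{h_0,\dots,h_n\}$ inside a longest step. The steps that cross $y$ alternate in direction.

We claim that some $\gamma$-class contains exactly one of these steps. Suppose not. Choose crossing steps $i<k$ in the same class with $k-i$ minimum. They have the same direction, so a crossing step $j$ of the opposite direction lies between them. This step belongs to a different class, which by assumption contains another crossing step $l$. By (S2), $i<l<k$. This contradicts the minimality of $k-i$, and proves the claim. Let $K_0$ be such a class.

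For each $\gamma$-class $K$, put $\xi_K=-1$ if $K\subseteq Z$ and $\xi_K=1$ otherwise. Any two distinct classes are distinguished by some cycle, so $\mathbb E[\xi_K\xi_{K'}]=0$ for $K\ne K'$. We have $\Phi(y)=\sum_Ka_K\xi_K$, where the coefficients are not random and $|a_{K_0}|=1$. Hence
$$\mathbb E|\Phi(y)|\ge\big|\mathbb E[\Phi(y)\xi_{K_0}]\big|=1 .$$
Integrating over $y$ gives
$$\mathbb E\|\Phi\|_1\ge\max_iw_i. \tag{1}$$

*Upper bound.* Fix $Z$. Decrease the weights on the heavier side of each $\alpha$-class to obtain weights $0\le w_i'\le w_i$ such that
$$\sum_i(w_i-w_i')=I_C,\qquad \sum_{e_i\in L}u_iw_i'=0\ \text{ for each $\alpha$-class }L\subseteq C .$$
Define $h_i'=h_{i-1}'+u_iw_i'$. The differences $h_i-h_i'$ lie in an interval of length at most $I_C$. Choose $h_0'$ so that $|h_i-h_i'|\le I_C/2$ for all $i$.

By (S2), the edges strictly between two consecutive members of an $\alpha$-class form a union of $\alpha$-classes. Their total displacement in the new walk is therefore zero. So each step of a class starts where the preceding step of that class ended, and the steps of the class form a closed walk. Since $s_i$ is constant on each class,
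$$\sum_i s_i\,J_{h_{i-1}',h_i'}=0 .$$

The $L^1$ distance between $J_{h_{i-1},h_i}$ and $J_{h_{i-1}',h_i'}$ is at most $w_i+w_i'\le2w_i$. It is also at most $|h_{i-1}-h_{i-1}'|+|h_i-h_i'|\le I_C$. Thus
$$\|\Phi\|_1\le\sum_i\min\{2w_i,I_C\}.$$
Take expectations, use the concavity of the minimum, and compare with (1). ∎

**Proof of Theorem 2.** Take $F=C$ and $w\equiv1$. By (T4), $G/C$ has a nowhere-zero $\mathbb A$-flow, which extends to a good flow of $G$. Lemma 5 gives $\mathbb E\,I_C>0$, so Lemma 4 gives a good flow of positive gain. By (∗), some good flow has fewer than $|E(C)|/4$ zero edges. Apply (T4) to its support. ∎

## 5. Circuits whose weight is spread out

Give each edge of $F$ *capacity* $\frac32$ and each link capacity $1$. Every cut has integer capacity, since it contains an even number of edges of $F$.

An *instance* is a triple $(G,F,w)$, with $F\neq\emptyset$, satisfying the following conditions.

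1. Every nonempty proper vertex set has a cut of capacity at least 4.
2. $F$ covers every vertex except possibly one, the *root* $\rho$.
3. If there is a root, it is incident with exactly four edges, none a loop. These *root edges* have prescribed nonzero values in $\mathbb A$ with sum zero.

**Proposition 6.** In an instance, choose $\theta_C\ge0$ for each circuit $C$ of $F$. Put $\tilde w(e)=\min\{w(e),\theta_C\}$ for $e\in C$. There is a good flow $\varphi$, taking the prescribed values on the root edges, with
$$g(\varphi)\ge\frac1{112}\sum_C\big(\tilde w(C)-36\,\theta_C\big).$$

We use induction on the number of circuits. Call a nonempty vertex set *closed* if it is a union of vertex sets of circuits of $F$.

### 5.1 Gluing over a tight cut

Suppose a closed set $X\subsetneq V(F)$ has $|\delta(X)|=4$. Let $v_1,\dots,v_4$ be the outer ends of these four links; they need not be distinct.

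We claim that the $v_j$ can be paired so that adding the two corresponding links to $G-X$ keeps every cut capacity at least 4. This is a case of Lovász's splitting-off theorem, and we include the short proof.

Let $\kappa(Y)$ be the capacity of $\delta(Y)$ in $G-X$. If a nonempty proper vertex set $Y$ of $G-X$ contains $v_j$ for exactly $i$ indices $j$, then the cuts of $Y$ and $Y\cup X$ in $G$ give
$$\kappa(Y)+\min\{i,4-i\}\ge4 .$$
So the pairing that matches $v_1$ with $v_j$ can fail only if some set $Y_j$ contains these two ends, avoids the other two, and has $\kappa(Y_j)\le3$.

Suppose all three pairings fail. Consider the four disjoint sets
$$Y_2\cap Y_3\cap Y_4,\quad Y_2\setminus(Y_3\cup Y_4),\quad Y_3\setminus(Y_2\cup Y_4),\quad Y_4\setminus(Y_2\cup Y_3).$$
Each contains exactly one $v_j$, so each has $\kappa\ge3$. Any two of these sets are separated by two of $Y_2,Y_3,Y_4$. Hence every edge lies in at least as many of the cuts $\delta(Y_j)$ as of these four cuts. This gives $12\le9$, a contradiction, and proves the claim.

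Choose a successful pairing. It creates no loop at the root, because the cut around the root still has capacity at least 4. Let each new root edge inherit the prescribed value of the root edge it replaces. We obtain an instance with fewer circuits, and apply induction to it.

Give each edge of $\delta(X)$ the value of the new link that replaced it. These four values are nonzero and sum to zero.

Now identify all vertices of $G$ outside $X$ to one root, deleting the edges between them, and prescribe these four values. This is again an instance with fewer circuits, and we apply induction to it.

The two flows agree on $\delta(X)$, so they combine to a good flow of $G$. Their gains add, which gives the required bound.

### 5.2 The base case

We may now assume that
$$|\delta(X)|\ge5\quad\text{for every closed }X\subsetneq V(F). \tag{2}$$
Let $G_0$ be $G$ with its root deleted, if it has one, and let $H=G_0/F$.

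A partition of $V(H)$ into $p\ge2$ parts has at least $(5p-4)/2\ge2(p-1)$ crossing edges. By (T2), $H$ has two disjoint spanning trees. In particular, $G_0$ is connected.

#### Step 1: a rank inequality

Call $D\subseteq F$ *free* if there are a spanning tree $S$ of $G_0$ and a spanning tree $T$ of $H$ such that $D,S,T$ are pairwise disjoint. The empty set is free, by the preceding paragraph.

Take the union of the cycle matroids of $G_0$ and $H$, treating the edges of $F$ as loops in the latter. The free sets are the independent sets of its dual, restricted to $F$. By (T3) and the dual rank formula, their rank function is
$$q(W)=\min_{W\subseteq Y\subseteq E(G_0)}\big(|Y|+2-c(G_0-Y)-c(H-Y)\big). \tag{3}$$
Also define
$$r(W)=|W|+1-c(G_0-W).$$

**Claim A.** If a nonempty $W\subseteq F$ meets exactly $k$ circuits of $F$, then
$$3q(W)\ge|W|+r(W)+1-3k .$$

*Proof.* Removing an edge of $F\setminus W$ from $Y$ does not increase the expression in (3). So the minimum is attained at some $Y=W\cup N$, where $N$ consists of links.

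Let $p$ be the number of components of $G_0-Y$ that meet one of the $k$ circuits, and let $j$ be the number of other components. Then $c(H-Y)\le j+k$, and
$$p+j\le c(G_0-W)+|N|. \tag{4}$$
We also have
$$2p+5j\le|W|+2|N|+4. \tag{5}$$

To prove (5), note that every link of $G$ leaving a component is in $N$ or is a root edge. So there are at most $2|N|+4$ such incidences in total. Each of the $j$ other components is a closed proper subset of $V(F)$, and has at least five of them by (2).

Deleting $W$ breaks the $k$ circuits into exactly $|W|$ paths, possibly single vertices. Each of the $p$ components contains at least one such path. If it contains exactly one, at most two edges of $F$ leave it. The capacity condition then forces a link to leave it, unless the component is all of $V(G)$. In that exceptional case $p=1$ and $j=0$, so (5) is immediate. Otherwise each of the $p$ components accounts for at least two paths and leaving links together. This proves (5).

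Adding (4) and (5) gives
$$3(p+2j-|N|)\le|W|+c(G_0-W)+4 .$$
By (3), $q(W)\ge|W|+2-k-(p+2j-|N|)$. Hence
$$3q(W)\ge2|W|-c(G_0-W)+2-3k=|W|+r(W)+1-3k. \qquad∎$$

#### Step 2: two trees and a flow

For $x\ge0$, let $W_x=\{e\in F:\tilde w(e)>x\}$. The matroid greedy algorithm gives a free set $D$ with
$$|D\cap W_x|=q(W_x)\quad\text{for all }x\ge0 .$$

**Claim B.** $H$ has disjoint spanning trees $T_\alpha,T_\beta$ such that $G_0-D-T_\alpha$ and $G_0-D-T_\beta$ are both connected.

*Proof.* Let $S$ and $T_\alpha$ witness that $D$ is free. Then $G_0-D-T_\alpha$ contains $S$, so it is connected. We find $T_\beta$ by the standard determinant argument for basis exchange.

Put $\widehat G=(G_0-D)/(F\setminus D)$. The graph $H$ arises from $\widehat G$ by identifying vertices. Let $\mathcal V$ and $\mathcal V_H$ be the $\mathbb F_2$-spaces of even-size vertex sets of $\widehat G$ and $H$. Represent each link by the sum of its ends. A set of links spans the relevant space exactly when it connects the graph.

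Let $\pi_1:\mathcal V\to\mathcal V_H$ be induced by the identification. Let $\pi_2:\mathcal V\to\mathcal V/\langle T_\alpha\rangle$ be the quotient map. Since $\pi_1$ maps $T_\alpha$ to a basis, the map $(\pi_1,\pi_2)$ is an isomorphism onto $\mathcal V_H\oplus\mathcal V/\langle T_\alpha\rangle$.

The links of $S$ connect $\widehat G$, so they contain a basis $S'$ of $\mathcal V$. Form the nonsingular matrix whose columns are the images of $S'$ under $(\pi_1,\pi_2)$. Laplace expansion along the rows of $\pi_1$ gives a partition $S'=T_\beta\cup R$ such that $\pi_1(T_\beta)$ and $\pi_2(R)$ are bases.

Thus $T_\beta$ is a spanning tree of $H$ disjoint from $T_\alpha$, and $T_\alpha\cup R$ connects $\widehat G$. Therefore $G_0-D-T_\beta$ is connected. ∎

Give the root edges their prescribed values, and give every link of $G_0$ the value $\gamma$. The resulting sums at the vertices of $H$, including root edges, add up to zero.

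Write these sums in the basis $\alpha,\beta$. Every even-size vertex set is the set of odd-degree vertices of some subset of any given spanning tree. So we can cancel the $\beta$-coordinates by adding $\beta$ on a subset of $T_\alpha$, and the $\alpha$-coordinates by adding $\alpha$ on a subset of $T_\beta$. This is Jaeger's construction [8].

Extend around the circuits of $F$ to obtain a good flow $\varphi$. For $\tau\in\{\alpha,\beta\}$, the graph $G_0-T_\tau$ has no link of value $\tau$. Call its cells the *$\tau$-cells*, and let $I_\tau$ be their total imbalance. We will prove
$$13I_\alpha+I_\beta\ge\sum_C\big(\tilde w(C)-36\,\theta_C\big). \tag{6}$$
One of $I_\alpha,I_\beta$ is then at least $\frac1{14}$ of the right side. Lemma 4, which leaves the root edges unchanged, then gives Proposition 6.

#### Step 3: one weight level

For $P\subseteq F$, define its *score* by
$$\sigma(P)=\begin{cases}|P|&\text{if $P$ is empty or $\varphi$ is constant on $P$,}\\ 2-|P|&\text{otherwise.}\end{cases}$$
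Every nonempty $P$ has $\sigma(P)\ge2-|P|$. Put $\sigma_\tau(x)=\sum_L\sigma(L\cap W_x)$, where $L$ ranges over the $\tau$-cells. Let $k(x)$ be the number of circuits meeting $W_x$.

**Claim C.** For every $x\ge0$,
$$13\sigma_\alpha(x)+\sigma_\beta(x)\ge|W_x|-36k(x).$$

*Proof.* Drop $x$ from the notation, and assume $W\ne\emptyset$. Put $q=q(W)$, $r=r(W)$ and $\lambda=r-q$.

Let $U_0$ be the space of cuts of $G_0$ contained in $W$. Let $U_\tau$ be the space of cuts of $G_0-T_\tau$ contained in $W$. Then $U_0\subseteq U_\tau$, and
$$\dim U_0=c(G_0-W)-1=|W|-r .$$
By Claim B, no nonempty subset of $D\cap W$ lies in $U_\tau$. Hence $\dim U_\tau\le|W|-q$, and so
$$\dim(U_\alpha+U_\beta)\le\dim U_0+2\lambda. \tag{7}$$

Call the nonempty intersections of $W$ with $\tau$-cells the *$\tau$-traces*. Any two edges of one $\tau$-trace form an element of $U_\tau$. Each trace therefore contains at most one edge of $D$, so there are at least $q$ $\alpha$-traces. With Claim A, this gives
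$$\sigma_\alpha\ge2q-|W|\ge\lambda+1-3k. \tag{8}$$

Join two edges of $W$ when they share an $\alpha$-trace or a $\beta$-trace. Call the resulting connected classes *blocks*. Let $b$ be the number of blocks with at least three edges, and let $B$ be their union.

The subsets of $B$ that meet every block evenly form a subspace of $U_\alpha+U_\beta$ of dimension $|B|-b$. By (7), its intersection with $U_0$ has dimension at least $|B|-b-2\lambda$. This intersection consists of cuts of $G_0$ contained in $B$. Hence
$$|B|-b-2\lambda\le c(G_0-B)-1 .$$

Suppose $G_0-B$ is disconnected. Each of its components is left by a positive even number of edges of $B$. By the capacity condition, this number is at least four unless the component is incident with a root edge. At most four components are incident with root edges. So $2|B|\ge4c(G_0-B)-8$, and this also holds when $G_0-B$ is connected. It follows that
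$$|B|-2b\le4\lambda+2. \tag{9}$$

Now consider a block with $n$ edges and $d$ traces, counting $\alpha$-traces and $\beta$-traces separately.

- If $d=2$, the block is both an $\alpha$-trace and a $\beta$-trace. Its flow values lie in one coset of $\{0,\alpha\}$ and one coset of $\{0,\beta\}$, so they are all equal. Its traces have total score $2n\ge n$.
- If $d\ge3$, then $n\ge2$. Its traces have total score at least $2d-2n\ge6-2n=n-3(n-2)$.

Summing over the blocks and using (9),
$$\sigma_\alpha+\sigma_\beta\ge|W|-3(|B|-2b)\ge|W|-12\lambda-6 .$$
Adding twelve times (8) proves the claim. ∎

#### Step 4: integration over the levels

We show that every $\tau$-cell $L$ satisfies
$$i(L)\ge\int_0^\infty\sigma(L\cap W_x)\,dx. \tag{10}$$
Let $C$ be the circuit containing $L$. Split $L=L_1\cup L_2$ according to flow value, with a heaviest edge of $L$ in $L_1$.

Suppose first that $L_2$ has an edge of weight at least $\theta_C$. Then $L\cap W_x$ carries both values for $x<\theta_C$, and is empty for $x\ge\theta_C$. The integral is at most zero, so (10) holds.

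Otherwise $\tilde w=w$ on $L_2$. Writing $n_j(x)=|L_j\cap W_x|$, we have
$$i(L)\ge\tilde w(L_1)-\tilde w(L_2)=\int_0^\infty\big(n_1(x)-n_2(x)\big)\,dx .$$
If $n_2(x)=0$, the integrand equals the score. If $n_2(x)>0$, then $n_1(x)\ge1$, and the integrand is at least $2-n_1(x)-n_2(x)$, which is the score. This proves (10).

Finally,
$$\int_0^\infty|W_x|\,dx=\tilde w(F),\qquad\int_0^\infty k(x)\,dx\le\sum_C\theta_C .$$
Integrating Claim C and applying (10) gives (6). This completes the proof of Proposition 6. ∎

## 6. Proofs of Theorems 3 and 1

**Proof of Theorem 3.** Consider the cut of a nonempty proper vertex set. If it contains no edge of $F$, it has at least four links. If it contains exactly two edges of $F$, it has at least one link. Otherwise it contains at least four edges of $F$. So $(G,F,w)$ is an instance without a root, and good flows exist by Proposition 6. Let $\Gamma$ be their maximum gain.

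Put $\theta_C=w(C)/8192$ and define $\tilde w$ as before. Call $C$ *spread* if $\tilde w(C)\ge64\,\theta_C$, and *concentrated* otherwise.

Apply Proposition 6 with these thresholds on the spread circuits and with threshold zero on the others. This gives
$$\Gamma\ge\frac{64-36}{112}\sum_{C\text{ spread}}\theta_C=\frac14\sum_{C\text{ spread}}\theta_C. \tag{11}$$

Now let $C$ be concentrated, and put $\mu=\max_{e\in C}w(e)$. Then $\theta_C>0$ and $\tilde w(C)<w(C)$, so $\mu>\theta_C$. Every $e\in C$ satisfies $w(e)\le(\mu/\theta_C)\,\tilde w(e)$. Summing gives $w(C)<64\mu$, that is, $\mu>128\,\theta_C$.

Fix one good flow and apply Lemma 5. If $\mathbb E\,I_C\le2\theta_C$, the lemma would give
$$\mu\le2\tilde w(C)<128\,\theta_C ,$$
a contradiction. So $\mathbb E\,I_C>2\theta_C$ for every concentrated circuit.

The random flow $\psi$ in Lemma 5 is the same for all circuits. Hence some outcome has total imbalance at least $2\sum_{C\text{ concentrated}}\theta_C$. Lemma 4 gives
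$$\Gamma\ge\frac14\sum_{C\text{ concentrated}}\theta_C. \tag{12}$$

Averaging (11) and (12) yields $\Gamma\ge\frac18\sum_C\theta_C=2^{-16}w(F)$. Now apply (∗). ∎

**Proof of Theorem 1.** We begin with the standard reduction. Take a weighted counterexample $G$ with the fewest edges and with no isolated vertices.

It is connected, since the covers of different components can be united cycle by cycle. It is loopless, since a loop can be added to one cycle of a cover of the remaining graph.

Suppose $\{e,f\}$ is a 2-edge cut. Contract $e$ and add its weight to $f$. Every cycle of $G/e$ lifts to a cycle of $G$, which contains $e$ exactly when it contains $f$. So a cover of $G/e$ lifts with the same weight, a contradiction. Thus $G$ is 3-edge-connected.

Suppose a vertex has degree at least four. Apply (T6), giving the new edge the total weight of the two edges it replaces. Again covers lift with the same weight. Thus $G$ is cubic.

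By (T5), write the all-$\frac13$ vector as a convex combination of perfect matchings with positive coefficients. A 3-edge cut of a cubic graph has sides of odd size, so every perfect matching meets it. The average intersection has size one, so each matching in the combination meets it exactly once.

Choose one of these matchings $M$ with $w(M)\le w(E)/3$, where $E=E(G)$. Then $F=E\setminus M$ is a 2-factor meeting every 3-edge cut, and $w(F)\ge\frac23w(E)$.

Let $\varphi$ be the flow given by Theorem 3, and let $X\subseteq F$ be its set of zero edges. For the three nonzero homomorphisms $\ell_1,\ell_2,\ell_3:\mathbb A\to\mathbb Z_2$, define the cycles
$$Z_i=F\,\triangle\,\{e:\ell_i(\varphi(e))=1\}.$$
Each nonzero element of $\mathbb A$ is mapped to 1 by exactly two of the $\ell_i$. So these cycles cover each edge of $M$ twice, each edge of $F\setminus X$ once, and each edge of $X$ three times. Their total weight is
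$$
\begin{aligned}
2w(E)-w(F)+2w(X)
&\le2w(E)-\Big(\frac12+2^{-15}\Big)w(F)\\
&\le\Big(\frac53-\frac1{49152}\Big)w(E).
\end{aligned}
$$
This contradicts the choice of $G$. ∎

By the minimax theorem, Theorem 1 also has a uniform form, analogous to the uniform covers by tours in [7]. Every bridgeless graph has a probability distribution on covers by three cycles under which each edge is covered at most $\frac53-\frac1{49152}$ times in expectation.
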